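\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\V{\mathcal{V}}
\newcommand\eps{\varepsilon}
\newcommand\nor[2]{\left\|#1\right\|_{#2}}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{crllr}{Corollary}[section]
\newtheorem{prpstn}{Proposition}[section]

\title{Stabilization and unique continuation for the nonlinear Schr\"odinger equation from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On a flat two-dimensional torus or a closed surface of negative curvature, the defocusing nonlinear Schr\"odinger equation is exponentially stabilized in $H^1$, for data of any size, by a damping supported in an arbitrary nonempty open set. On $\T^3$, a neighborhood of one closed geodesic is enough for the cubic equation. No geometric control condition is assumed in these cases. The main step is a unique continuation theorem for the nonlinear equation, focusing or defocusing. We also treat surfaces with boundary under geometric control.
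\end{abstract}

{\bf AMS subject classifications.} 93D15, 35Q55, 35B60, 93B07

\tableofcontents

\section*{Introduction}

Let $M$ be a compact connected Riemannian manifold and $P$ a real polynomial of degree at most $p$, where $p\geq1$. We consider large solutions of the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
i\partial_tu+\Delta u=f(u),\qquad f(u)=P(|u|^2)u,
\end{equation}
which are observed or damped only on an open set $\omega\subset M$.

On the circle, C. Laurent \cite{L1} stabilized the cubic equation from any open set. There, every open set satisfies the Geometric Control Condition (GCC), which asks that all geodesics meet $\omega$. In higher dimension, the \emph{linear} equation does not always need GCC. It is observable from every nonempty open set on flat tori, by S. Jaffard \cite{Ja} and V. Komornik \cite{Ko}, and on negatively curved surfaces, by S. Dyatlov, L. Jin and S. Nonnenmacher \cite{DJN}. To our knowledge, whether large solutions of the nonlinear equation can be stabilized from such sets has remained open, even for the cubic equation on $\T^2$. We answer this question in dimension $2$, and partly in dimension $3$.

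Throughout, $(M,\omega)$ belongs to one of the following cases.
\begin{itemize}
\item[(A)] $M=\R^2/\Gamma$ is a flat torus and $\omega$ is any nonempty open set.
\item[(B)] $M=\T^3=\R^3/(2\pi\Z)^3$, $p=1$, and $\omega$ is any open set containing a closed geodesic.
\item[(C)] $M$ is a closed surface with Anosov geodesic flow, for instance of negative curvature, and $\omega$ is any nonempty open set.
\item[(D)] $M$ is a compact surface with smooth boundary, with no contact of infinite order between geodesics and $\partial M$. The Laplacian has Dirichlet conditions, and $\omega$ is a relatively open set satisfying GCC for generalized geodesics \cite{BLR}.
\end{itemize}
Solutions are taken in the space
$$Y_T=C([0,T],H^1)\cap L^{4p}([0,T],C(M)),$$
where the Cauchy problem with data in $H^1$ is locally well posed. Our first result has no sign or size assumption.

\begin{thrm}\label{thmuc}
Let $T>0$ and let $u\in Y_T$ solve \eqref{nls}. If $\partial_tu=0$ on $]0,T[\times\omega$, then $\partial_tu=0$ on $]0,T[\times M$. If $u=0$ on $]0,T[\times\omega$, then $u=0$.
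\end{thrm}

For $a\in C^\infty(M)$ real valued, we use the damping introduced by B. Dehman, P. G\'erard and G. Lebeau \cite{DGL}:
\begin{equation}\label{damped}
\left\{\begin{array}{rcl}
i\partial_tu+\Delta u-a(1-\Delta)^{-1}a\,\partial_tu&=&f(u)\quad\textnormal{on } [0,+\infty[\times M\\
u(0)&=&u_0\in H^1.
\end{array}\right.
\end{equation}
Assume that $P>0$ on $[0,+\infty[$, the model being $f(u)=(1+|u|^2)u$. Let $Q$ be the primitive of $P$ vanishing at $0$. The energy $\mathcal E(u)=\int_M|\nabla u|^2+Q(|u|^2)$ satisfies
\begin{equation}\label{energy}
\mathcal E(u(t))-\mathcal E(u_0)=-2\int_0^t\nor{a\partial_tu(s)}{H^{-1}}^2ds.
\end{equation}

\begin{thrm}\label{thmstab}
Assume that $P>0$ on $[0,+\infty[$ and that $a$ does not vanish on $\omega$. There is $\gamma>0$ such that, for every $R_0>0$, one can find $C>0$ for which the solutions of \eqref{damped} with $\nor{u_0}{H^1}\leq R_0$ satisfy
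$$\nor{u(t)}{H^1}\leq Ce^{-\gamma t}\nor{u_0}{H^1},\qquad t\geq0.$$
\end{thrm}

In cases (A) and (C), any $a\not\equiv0$ is therefore allowed. By odd or even reflection, case (A) gives both theorems on a rectangle with Dirichlet or Neumann conditions, for any nonempty open $\omega$ and any nonzero $a$ with compact support in the interior. Some assumption on $M$ is needed. On the round sphere, if $\supp a$ misses an equator, the spherical harmonics concentrating on it rule out uniform decay, even for $P=1$.

Exponential decay for \eqref{damped} was proved in \cite{DGL} on closed surfaces, and by C. Laurent \cite{L2} on some three-dimensional manifolds, under GCC and an assumption of unique continuation. C. Loyola \cite{Lo} removed the second assumption and kept GCC; this is the closest result to ours. It relies on a propagation of analyticity due to C. Laurent and C. Loyola \cite{LL1,LL2}, which originates in the work of J. Hale and G. Raugel \cite{HR}. For a damping of the form $ia(x)u$, K. Le Balc'h and J. Martin \cite{LBM} on tori, and M. Cavalcanti et al. \cite{CC} on domains, work under geometric assumptions of multiplier type. For arbitrary open sets of tori, L. Rosier and B.-Y. Zhang \cite{RZ} obtained stabilization of small data. The linear observability theorems with a potential of N. Burq and M. Zworski \cite{BZ12}, J. Bourgain, N. Burq and M. Zworski \cite{BBZ}, and N. Anantharaman and F. Maci\`a \cite{AM} require the potential to be independent of time. They do not apply to the linearization of \eqref{nls}.

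The obstacle is Theorem \ref{thmuc}. The boundary of a small disc has the wrong convexity for classical Carleman estimates. Theorems of Holmgren type \cite{Ta} need analyticity in time, which solutions of NLS do not have in general, and their nonlinear analogue can fail \cite{Me}. We do not settle the case of an arbitrary open subset of $\T^3$, nor that of the damping $ia(x)u$.

\bigskip

We follow the scheme of \cite{L1}, itself built on \cite{DGL}: propagation of compactness, propagation of regularity, unique continuation, and an argument by contradiction. The central observation of \cite{L1} is that a function of mean zero on the circle is a derivative. A commutator with the Schr\"odinger operator then moves the observation around the circle at high frequency, at the price of a very weak norm of the source term.

We use this observation twice on tori. First, combined with a Carleman estimate in one variable, it gives observability from a slab with an arbitrary time dependent potential. Second, applied in a thin cone of frequencies, it replaces the observation by its average along the axis of the cone. In dimension $2$, that average is always bounded below on a slab. Averaging along resonant directions is familiar from \cite{BZ12,AM}, but here the potential is never averaged, because the slab estimate holds for all potentials. We obtain propagation of compactness for the linearization of \eqref{nls} around any solution.

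It follows that a solution which is stationary on $\omega$ is, locally, an analytic function of its low frequencies. This reconstruction is the idea of \cite{HR,LL1,Lo}; we deduce it from the inverse function theorem, directly in $H^1$. On tori, we apply it to the space translates of the solution, in the spirit of S. Angenent \cite{An}. This gives analyticity in space, and Theorem \ref{thmuc} follows at once. In case (B), infinitely many modes count as low frequencies, and analyticity is only obtained across the geodesic, which is enough. In cases (C) and (D), we use resolvent estimates as in \cite{BZ04}, and time translates as in \cite{Lo}.

\bigskip

\textbf{Notation.} We set $L=i\partial_t+\Delta$ and $A=1-\Delta$. The space $H^s$ has the norm $\nor{A^{s/2}u}{L^2}$, so that $H^1$ means $H^1_0$ in case (D). We write $L^qX$ for $L^q([0,T],X)$, and $L^2(\Omega_T)$ for $L^2(]0,T[\times\Omega)$ if $\Omega\subset M$. Analytic means real analytic, between real Banach spaces.

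We fix an open set $\omega_0$ with $\overline{\omega_0}\subset\omega$ such that $(M,\omega_0)$ belongs to the same case as $(M,\omega)$. In case (B), we take a tube around the geodesic. In case (D), $\omega_0$ exists by compactness and continuity of the generalized geodesic flow.

On a torus $\R^d/\Gamma$, frequencies belong to $\Gamma^*=\{k: k\cdot\Gamma\subset2\pi\Z\}$. We set $E=\R^2$ in case (A), and let $E$ be the plane orthogonal to the geodesic in case (B). The orthogonal projection of $k$ on $E$ is denoted by $k'$, and $\Pi_R$ is the projector on the frequencies $|k'|\leq R$. In cases (C) and (D), $\Pi_R=1_{[0,R^2]}(-\Delta)$. Thus $\Pi_R$ has finite rank, except in case (B).

\section{Some properties of the spaces $Y_T$}

\begin{lmm}\label{strich}
There is $\sigma\in\,]0,1[$ such that, if $Lw=F$ on $[0,T]$,
\begin{align}
\nor{w}{Y_T}&\leq C\left(\nor{w(0)}{H^1}+\nor{F}{L^1H^1}\right),\label{str1}\\
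\nor{w}{L^{2p}L^\infty}&\leq C\left(\nor{w(0)}{H^\sigma}+\nor{F}{L^1H^\sigma}\right).\label{str2}
\end{align}
The constant is uniform for bounded $T$.
\end{lmm}
\begin{proof}
By Duhamel's formula, Minkowski's inequality and density, it suffices to consider $w=e^{it\Delta}\phi$ with $\phi$ a finite sum of eigenfunctions.

On a compact surface, for $q>2$ and $1/q+1/r=1/2$, we have
$$\nor{e^{it\Delta}\phi}{L^qL^r}\leq C\nor{\phi}{H^{4/(3q)}}.$$
This is proved in \cite{BGT} without boundary, with the better exponent $1/q$, and in \cite{BSS} with boundary. The operator $A^{-s/2}$ maps $L^r$ into $L^\infty$ for $s>2/r=1-2/q$. Hence $e^{it\Delta}$ maps $H^\sigma$ into $L^qL^\infty$ for $\sigma>1-2/(3q)$. Take $q=4p$.

On $\T^3$, let $\phi_N$ have frequencies at most $N$. For $q>10/3$, it is proved in \cite{KV} that $\nor{e^{it\Delta}\phi_N}{L^qL^q}\leq CN^{3/2-5/q}\nor{\phi_N}{L^2}$. By Bernstein's inequality, $e^{it\Delta}$ maps the Besov space $B^{3/2-2/q}_{2,1}$ into $L^qL^\infty$. The choice $q=7/2$ gives \eqref{str2} for $\sigma>13/14$. Real interpolation \cite{BL} between $q=7/2$ and $q=5$ shows that $e^{it\Delta}$ maps $B^1_{2,4}$ into $L^4L^\infty$. Since $H^1\subset B^1_{2,4}$, this gives \eqref{str1}.
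\end{proof}

The Leibniz rule and H\"older's inequality give, for $m\leq2p$ and uniformly for bounded $T$,
\begin{equation}\label{multi}
\nor{u_0u_1\cdots u_m}{L^2H^1}\leq C\prod_{j=0}^m\nor{u_j}{Y_T},\qquad
\nor{u_1\cdots u_m}{L^2L^\infty}\leq C\prod_{j=1}^m\nor{u_j}{Y_T}.
\end{equation}

We shall study the linear equation
\begin{equation}\label{lin}
Lw=\V w+F,\qquad \V w=Vw+W\overline w,\qquad V,W\in L^2([0,T],C(M)).
\end{equation}
Constants may depend on $T$, $V$ and $W$. By \eqref{multi}, this class contains the linearization of \eqref{nls} at $u\in Y_T$, for which $V=\partial_zf(u)$ and $W=\partial_{\bar z}f(u)$.

\begin{lmm}
If $w\in C([0,T],L^2)$ solves \eqref{lin}, then for every $t_0\in[0,T]$ and every interval $I\subset[0,T]$ of positive length,
\begin{align}
\nor{w}{L^\infty L^2}+\nor{Lw}{L^2L^2}&\leq C\left(\nor{w(t_0)}{L^2}+\nor{F}{L^2L^2}\right),\label{gron1}\\
\nor{w}{L^\infty L^2}&\leq C_I\left(\nor{w}{L^2(I\times M)}+\nor{F}{L^2L^2}\right).\label{gron2}
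\end{align}
\end{lmm}
\begin{proof}
The first estimate follows from Gronwall's lemma and the equation. The second one follows by averaging over $t_0\in I$.
\end{proof}

\section{Existence of a solution to NLS with and without damping}

The results of this section are standard, see \cite{DGL,L2}. We give the argument in the spaces used here.

\begin{prpstn}\label{flow}
For every $R_0>0$ and every small enough $\tau>0$, equation \eqref{nls} with $u(0)=\phi$ and $\nor{\phi}{H^1}<R_0$ has a unique solution $S(\phi)\in Y_\tau$. The map $S$ is analytic, and $DS(\phi)\psi$ is the solution of the linearized equation with initial datum $\psi$.
\end{prpstn}
\begin{proof}
By \eqref{str1} and \eqref{multi}, the map
$$u\mapsto\int_0^te^{i(t-s)\Delta}f(u(s))\,ds$$
is a continuous polynomial map of $Y_\tau$. Its Lipschitz constant on a fixed ball is $O(\tau^{1/2})$. The contraction principle gives existence and uniqueness. The analytic implicit function theorem, applied to Duhamel's formula, gives the rest.
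\end{proof}

\begin{thrm}\label{exist}
Assume $P>0$ on $[0,+\infty[$. For $u_0\in H^1$, system \eqref{damped} has a unique solution belonging to $Y_T$ for all $T$. It satisfies \eqref{energy}, and $\nor{u}{Y_T}\leq C(T,R_0)\nor{u_0}{H^1}$ if $\nor{u_0}{H^1}\leq R_0$.
\end{thrm}
\begin{proof}
The operator $B=aA^{-1}a$ is self-adjoint on $L^2$ and maps $H^s$ into $H^{s+2}$ for $s=-1,0$. If $v\in H^{-1}$ and $v=-iBv$, then $v\in L^2$, hence $v=0$. By the Fredholm alternative, $1+iB$ is invertible on $H^{-1}$ and on $L^2$. The equation is thus equivalent to
$$Lu=f(u)+B_1\left(f(u)-\Delta u\right),\qquad B_1=-iB(1+iB)^{-1},$$
where $B_1$ also gains two derivatives. The previous fixed point argument applies on a time interval depending only on $\nor{u_0}{H^1}$. It gives Lipschitz dependence on $u_0$ and a bound by $C\nor{u_0}{H^1}$.

Regularity in $H^2$ persists, by Gronwall's lemma and the inequality $\nor{f(u)}{H^2}\leq C(1+\nor{u}{L^\infty}^{2p})\nor{u}{H^2}$. For solutions in $H^2$,
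$$\frac d{dt}\mathcal E(u)=2\Re\left(f(u)-\Delta u,\partial_tu\right)=-2(B\partial_tu,\partial_tu).$$
This is \eqref{energy}, which extends to $H^1$ by density. Finally, $\mathcal E(u)\geq c\nor{u}{H^1}^2$, and the two quantities are equivalent on bounded sets. We can therefore iterate the local result.
\end{proof}

\section{Observability from a slab}

In this section, $M=\R^d/\Gamma$. A \emph{slab} is a set $\Sigma=\{x:\ell\cdot x\in J\}$, where $\ell\in\Gamma^*\setminus\{0\}$ and $J$ is a nonempty open arc of $\R/2\pi\Z$. The first lemma is the commutator identity of \cite[Section 4]{L1}, written in Fourier variables.

\begin{lmm}\label{transport}
Let $\ell\in\Gamma^*\setminus\{0\}$ and $R\geq|\ell|^2$. Let $z\in C([0,T],L^2)$, with $Lz\in L^1L^2$, contain only frequencies $k$ such that $|k\cdot\ell|\geq R$. Then
$$\left|\int_0^T\!\!\int_Me^{i\ell\cdot x}|z|^2\right|\leq\frac2R\nor{z}{L^\infty L^2}\left(\nor{z}{L^\infty L^2}+\nor{Lz}{L^1L^2}\right).$$
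\end{lmm}
\begin{proof}
Let $c_k$ and $G_k$ be the coefficients of $z$ and $Lz$ in the orthonormal Fourier basis. We have $\int_Me^{i\ell\cdot x}|z|^2=\sum_kc_k\overline{c_{k+\ell}}$ and
$$\frac d{dt}\left(c_k\overline{c_{k+\ell}}\right)=i\left(2k\cdot\ell+|\ell|^2\right)c_k\overline{c_{k+\ell}}-iG_k\overline{c_{k+\ell}}+ic_k\overline{G_{k+\ell}}.$$
If $c_k\not\equiv0$, the factor $2k\cdot\ell+|\ell|^2$ has modulus at least $R$. Divide by it, integrate in time, and sum using the Cauchy--Schwarz inequality.
\end{proof}

We next need a Carleman estimate whose weight depends on one space variable. Such weights were used in \cite{MOR,L2}, and the computation below is of the kind found in \cite{EKPV}. Outside the hypersurface $H=\{\ell\cdot x\in2\pi\Z\}$, take the determination $\ell\cdot x\in\,]0,2\pi[$ and set
$$r=1+\frac{\ell\cdot x}{|\ell|},\qquad r_1=1+\frac{2\pi}{|\ell|},\qquad \partial_r=\frac{\ell}{|\ell|}\cdot\nabla,$$
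$$K=\frac{16r_1^2}{T^2},\qquad \varphi=\lambda\left(r^2-K(t-T/2)^2\right).$$

\begin{lmm}\label{carleman}
Let $\lambda\geq\sqrt K$. If $z\in C([0,T],L^2)$ vanishes near $t=0$, near $t=T$ and near $H$, and $Lz\in L^2L^2$, then
$$\nor{e^\varphi z}{L^\infty L^2}\leq2\lambda^{-3/4}\nor{e^\varphi Lz}{L^2L^2}.$$
\end{lmm}
\begin{proof}
By convolution, we may assume $z$ smooth. Put $v=e^\varphi z$ and $g=e^\varphi Lz$. Then $(\partial_t-\mathcal A-\mathcal S)v=-ig$, where
$$\mathcal A=i(\Delta+4\lambda^2r^2),\qquad \mathcal S=\partial_t\varphi-i(4\lambda r\partial_r+2\lambda)$$
are respectively skew-symmetric and symmetric. We compute
$$(\partial_t\mathcal S)+[\mathcal S,\mathcal A]=-2K\lambda-8\lambda\partial_r^2+32\lambda^3r^2\geq\lambda^3.$$
With norms and scalar product in $L^2L^2$, this gives
\begin{align*}
\|g\|^2&=\|(\partial_t-\mathcal A)v\|^2+\|\mathcal Sv\|^2+\left(((\partial_t\mathcal S)+[\mathcal S,\mathcal A])v,v\right)\\
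&\geq\|\mathcal Sv\|^2+\lambda^3\|v\|^2.
\end{align*}
Since $\frac d{dt}\nor{v(t)}{L^2}^2=2\Re(\mathcal Sv-ig,v)_{L^2}$, we obtain
$$\nor{v}{L^\infty L^2}^2\leq2(\|\mathcal Sv\|+\|g\|)\|v\|\leq4\lambda^{-3/2}\|g\|^2.\qedhere$$
\end{proof}

\begin{thrm}\label{slab}
For every slab $\Sigma$, there is $C_\Sigma$ such that all solutions $w\in C([0,T],L^2)$ of \eqref{lin} satisfy
$$\nor{w}{L^\infty L^2}\leq C_\Sigma\left(\nor{w}{L^2(\Sigma_T)}+\nor{F}{L^2L^2}\right).$$
\end{thrm}
\begin{proof}
After a translation, we may assume $0\in J$. Let $J'$ be an open arc with $0\in J'$ and $\overline{J'}\subset J$, and let $\Sigma'$ be the corresponding slab. Take $\kappa\in C_0^\infty(]-1,1[)$ nonnegative with integral $1$, and set
$$w_\delta=\rho_\delta w=\int\kappa(s)\,w(t,x-\delta s\ell/|\ell|)\,ds.$$
No constant below depends on $\delta$. For small $\delta$,
\begin{equation}\label{moll}
\nor{w_\delta}{L^2(\Sigma'_T)}\leq\nor{w}{L^2(\Sigma_T)},\qquad \nor{\partial_rw_\delta}{L^2(\Sigma'_T)}\leq C\delta^{-1}\nor{w}{L^2(\Sigma_T)}.
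\end{equation}
The norm of $[\rho_\delta,V(t)]$ on $L^2$ is at most the modulus of continuity of $V(t)$ at scale $\delta$, and likewise for $W$. By dominated convergence, $Lw_\delta=\V w_\delta+F_\delta$ with
$$\nor{F_\delta}{L^2L^2}\leq\nor{F}{L^2L^2}+\eps(\delta)\nor{w}{L^\infty L^2},\qquad \eps(\delta)\to0\textnormal{ as }\delta\to0.$$

\emph{First step: the estimate of $w_\delta$.} Let $\chi$ be a smooth function of $\ell\cdot x$ with values in $[0,1]$, equal to $0$ near $H$ and to $1$ outside a compact subset of $\Sigma'$. Let $\theta\in C_0^\infty(]0,T[)$ be real and equal to $1$ on $[T/4,3T/4]$. The function $z=\theta\chi w_\delta$ satisfies
$$Lz=\V z+\theta\chi F_\delta+\theta[\Delta,\chi]w_\delta+i\theta'\chi w_\delta.$$
We apply Lemma \ref{carleman}. For large $\lambda$, the term $\V z$ is absorbed, because $V,W\in L^2L^\infty$. We have $\varphi\leq0$ on $\supp\theta'$. On the interval $I=\{K(t-T/2)^2\leq1/2\}$, we have $\theta=1$ and $\varphi\geq\lambda/2$. Using \eqref{moll} for the commutator and for $(1-\chi)w_\delta$, we get
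$$\nor{w_\delta}{L^2(I\times M)}\leq Ce^{-\lambda/2}\nor{w_\delta}{L^\infty L^2}+C_\lambda\left(\delta^{-1}\nor{w}{L^2(\Sigma_T)}+\nor{F_\delta}{L^2L^2}\right),$$
with $C$ independent of $\lambda$. We insert this in \eqref{gron2} and fix $\lambda$ large:
\begin{equation}\label{low}
\nor{w_\delta}{L^\infty L^2}\leq C\left(\delta^{-1}\nor{w}{L^2(\Sigma_T)}+\nor{F}{L^2L^2}+\eps(\delta)\nor{w}{L^\infty L^2}\right).
\end{equation}

\emph{Second step: the estimate of $w-w_\delta$.} Put $N=\nor{w}{L^\infty L^2}+\nor{F}{L^2L^2}$. Let $h$ be the part of $w-w_\delta$ with frequencies $|k\cdot\ell|\geq\delta^{-1/2}$. The symbol of $1-\rho_\delta$ is bounded by $\min(2,\delta|k\cdot\ell|/|\ell|)$. Hence
$$\nor{w-w_\delta-h}{L^\infty L^2}\leq C\delta^{1/2}N,\qquad \nor{h}{L^\infty L^2}+\nor{Lh}{L^1L^2}\leq CN.$$
Choose a real trigonometric polynomial $b$ in the variable $\ell\cdot x$, with mean $1$, such that $b\leq\frac12+C1_{\Sigma'}$. A Fej\'er mean of a bump function supported in $J'$ will do. For small $\delta$, Lemma \ref{transport} applies to each nonzero frequency of $b$, and
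$$\nor{h}{L^2L^2}^2\leq\int_0^T\!\!\int_Mb|h|^2+C\delta^{1/2}N^2\leq\frac12\nor{h}{L^2L^2}^2+C\nor{h}{L^2(\Sigma'_T)}^2+C\delta^{1/2}N^2.$$
By \eqref{moll}, $\nor{h}{L^2(\Sigma'_T)}\leq2\nor{w}{L^2(\Sigma_T)}+C\delta^{1/2}N$. Therefore
\begin{equation}\label{high}
\nor{w-w_\delta}{L^2L^2}\leq C\nor{w}{L^2(\Sigma_T)}+C\delta^{1/4}N.
\end{equation}
Estimates \eqref{gron2}, \eqref{low} and \eqref{high} give
$$N\leq C\delta^{-1}\nor{w}{L^2(\Sigma_T)}+C\nor{F}{L^2L^2}+C\left(\eps(\delta)+\delta^{1/4}\right)N.$$
It remains to fix $\delta$ small.
\end{proof}

\section{Propagation of compactness}

We return to the four cases of the Introduction.

\begin{thrm}\label{compact}
Let $(w_n)$ be bounded in $C([0,T],L^2)$, with $Lw_n=\V w_n+F_n$ and $\V$ as in \eqref{lin}. Assume that
$$F_n\to0\textnormal{ in }L^2L^2,\qquad w_n\to0\textnormal{ in }L^2(]0,T[\times\omega_0),$$
and that $\Pi_Rw_n(0)\to0$ in $L^2$ for every $R$. Then $w_n\to0$ in $L^\infty L^2$.
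\end{thrm}
\begin{proof}[Proof in cases (A) and (B)]
We write $m(D')$ for the Fourier multiplier with symbol $m(k')$. It commutes with $L$, and with complex conjugation if $m$ is real and even.

\emph{First step: low frequencies.} Let $m\in C_0^\infty(E)$ be real, even and equal to $1$ on the unit ball. For $b\in C(M)$, the norm of $[m(D'/R),b]$ on $L^2$ is at most $C\nor{b}{L^\infty}$. It tends to $0$ as $R\to\infty$: this is clear for exponentials, and follows in general by density. By dominated convergence, $m(D'/R)w_n$ solves \eqref{lin} with a source of norm at most $C\nor{F_n}{L^2L^2}+\eps(R)$, where $\eps(R)\to0$. Its initial datum tends to $0$ as $n\to\infty$. So \eqref{gron1} gives
$$\limsup_n\nor{m(D'/R)w_n}{L^\infty L^2}\leq C\eps(R).$$
Since $\Pi_{R'}=\Pi_{R'}m(D'/R)$ for $R\geq R'$, we obtain
\begin{equation}\label{escape}
\Pi_Rw_n\to0\textnormal{ in }L^\infty L^2\quad\textnormal{for every }R.
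\end{equation}

\emph{Second step: localization in a cone.} Let $\mu$ be a real, even, continuous function on the unit circle of $E$. Extend it by homogeneity of degree $0$, with $\mu(0)=0$, and set $z_n=\mu(D')w_n$. For fixed $\ell$, we have $\mu(k'+\ell')-\mu(k')\to0$ as $|k'|\to\infty$. By density again, for every $b\in C(M)$, the norm of $[\mu(D'),b](1-\Pi_R)$ tends to $0$ as $R\to\infty$. By \eqref{escape}, $[\mu(D'),b]w_n(t)\to0$ for every $t$, and the same holds for $\overline{w_n}$.

Fix a continuous $\beta\geq0$, not identically zero, supported in $\omega_0$ and invariant under the translations by $E^\perp$. Its frequencies lie in $\Gamma^*\cap E$. By dominated convergence,
\begin{equation}\label{cone}
Lz_n-\V z_n\to0\textnormal{ in }L^2L^2,\qquad \int_0^T\!\!\int_M\beta|z_n|^2\to0.
\end{equation}

\emph{Third step: averaging along the axis of the cone.} Let $\xi\in E$ be a unit vector. For $b\in C(M)$, put
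$$b_\xi(x)=\lim_{s\to\infty}\frac1s\int_0^sb(x+s'\xi)\,ds'.$$
On trigonometric polynomials, this operation keeps the frequencies orthogonal to $\xi$. It is a contraction for the uniform norm, so the limit is uniform for every $b\in C(M)$.

The function $\beta_\xi$ is continuous and nonnegative, with positive mean. Its frequencies lie in $\Gamma^*\cap E\cap\xi^\perp$. As $E$ is a plane, this is a discrete subgroup of a line, hence $\{0\}$ or $\Z\ell_0$. So $\beta_\xi$ is either constant or a function of $\ell_0\cdot x$. In both cases, $\beta_\xi\geq c>0$ on some slab $\Sigma$.

Let $C_\Sigma$ be given by Theorem \ref{slab}, and choose $\eps>0$ with $2\eps TC_\Sigma^2\leq c/4$. Let $b$ be a real trigonometric polynomial with frequencies in $\Gamma^*\cap E$ such that $\nor{\beta-b}{L^\infty}\leq\eps$. The finitely many frequencies $\ell$ of $b-b_\xi$ are not orthogonal to $\xi$. Thus there are $c'>0$ and a symmetric open neighborhood $U_\xi$ of $\{\xi,-\xi\}$ in the unit circle such that $|\eta\cdot\ell|\geq c'$ for all these $\ell$ and all $\eta\in U_\xi$.

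Suppose that $\mu$ is supported in $U_\xi$. The frequencies of $(1-\Pi_R)z_n$ then satisfy $|k\cdot\ell|=|k'\cdot\ell|\geq c'R$. Lemma \ref{transport} and \eqref{escape} show that, for all large $R$,
$$\limsup_n\left|\int_0^T\!\!\int_M(b-b_\xi)|z_n|^2\right|\leq\frac CR.$$
This upper limit is therefore $0$. Since $\beta_\xi\leq\beta-(b-b_\xi)+2\eps$, we deduce from \eqref{cone} that
$$c\nor{z_n}{L^2(\Sigma_T)}^2\leq2\eps T\nor{z_n}{L^\infty L^2}^2+o(1).$$
Theorem \ref{slab} now yields $\nor{z_n}{L^\infty L^2}\leq\frac12\nor{z_n}{L^\infty L^2}+o(1)$, that is, $z_n\to0$.

Finitely many sets $U_\xi$ cover the circle. With a subordinate partition of unity made of even functions $\mu_j$, we conclude that
$$w_n=\Pi_0w_n+\sum_j\mu_j(D')w_n\to0.\qedhere$$
\end{proof}

\begin{proof}[Proof in cases (C) and (D)]
For large $\tau$ and $v\in H^2$, we have
\begin{equation}\label{resolvent}
\nor{v}{L^2}\leq C\nor{v}{L^2(\omega_0)}+C\frac{\log\tau}{\sqrt\tau}\nor{(\Delta+\tau)v}{L^2}.
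\end{equation}
In case (C), this is \cite[Theorem 2]{DJN} for a multiplication operator, with $h=\tau^{-1/2}$. In case (D), the theorem of \cite{BLR} and Duhamel's formula give, for some $T_0$ and for $z$ satisfying the Dirichlet condition,
$$\nor{\partial_tz(0)}{L^2}\leq C\nor{\partial_tz}{L^2(]0,T_0[\times\omega_0)}+C\nor{(\partial_t^2-\Delta)z}{L^1([0,T_0],L^2)}.$$
The choice $z=e^{i\sqrt\tau t}v$ gives \eqref{resolvent}, even without the logarithm.

For $\tau$ bounded from above, the spectral theorem gives $\nor{v}{L^2}\leq\eps\nor{(\Delta+\tau)v}{L^2}+C_\eps\nor{v}{H^{-2}}$. Hence, for every $\eps>0$ and all $\tau\in\R$,
$$\nor{v}{L^2}\leq C\nor{v}{L^2(\omega_0)}+\eps\nor{(\Delta+\tau)v}{L^2}+C_\eps\nor{v}{H^{-2}}.$$
Let $\theta\in C_0^\infty(]0,T[)$ be equal to $1$ on an interval. By Plancherel's theorem in time,
$$\nor{\theta w_n}{L^2L^2}\leq C\nor{w_n}{L^2(]0,T[\times\omega_0)}+\eps\nor{L(\theta w_n)}{L^2L^2}+C_\eps\nor{\theta w_n}{L^2H^{-2}}.$$
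We have $w_n(0)\rightharpoonup0$, and $w_n(t)$ is a bounded real linear function of $(w_n(0),F_n)$. So $w_n(t)\rightharpoonup0$ for each $t$, and the last term tends to $0$ by Rellich's theorem and dominated convergence. As $L(\theta w_n)$ is bounded and $\eps$ is arbitrary, $\theta w_n\to0$ in $L^2L^2$. We conclude with \eqref{gron2}.
\end{proof}

We now pass to the energy space. In the next two statements, $u\in Y_T$ solves \eqref{nls} and $\V$ is the linearization of $f$ at $u$. The function $a\in C^\infty(M)$ is real and does not vanish on $\overline{\omega_0}$.

\begin{lmm}\label{shift}
Let $w_n\in Y_T$ solve $Lw_n=\V w_n$, with $w_n(0)\rightharpoonup0$ in $H^1$ and $a\partial_tw_n\to0$ in $L^2H^{-1}$. Then $z_n=A^{1/2}w_n$ is bounded in $C([0,T],L^2)$, and
$$Lz_n-\V z_n\to0\textnormal{ in }L^2L^2,\qquad z_n\to0\textnormal{ in }L^2(]0,T[\times\omega_0).$$
\end{lmm}
\begin{proof}
Estimates \eqref{str1} and \eqref{multi}, used on short subintervals, show that $w_n$ is bounded in $Y_T$. By Rellich's theorem and \eqref{gron1}, $w_n\to0$ in $L^\infty L^2$. Hence $z_n(t)\rightharpoonup0$ in $L^2$ for every $t$.

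With the notation $K_b=A^{1/2}bA^{-1/2}-b$, we have
$$Lz_n-\V z_n=K_Vz_n+K_W\overline{z_n}.$$
Let $u^j=1_{[0,j]}(A)u$. Since $Lu\in L^1H^1$, estimate \eqref{str1} gives $u^j\to u$ in $Y_T$. Put $V^j=\partial_zf(u^j)$, which belongs to $C([0,T],C^\infty(M))$. By \eqref{multi}, uniformly in $n$ and $j$,
\begin{align*}
\nor{(K_V-K_{V^j})z_n}{L^2L^2}&\leq\nor{(V-V^j)w_n}{L^2H^1}+\nor{(V-V^j)z_n}{L^2L^2}\\
&\leq C\nor{u-u^j}{Y_T}.
\end{align*}
For fixed $j$, the operators $K_{V^j(t)}$ are bounded uniformly in $t$, and compact by Lemma \ref{commut} of the Appendix. So $K_{V^j}z_n\to0$ in $L^2L^2$. Thus $K_Vz_n\to0$, and in the same way $K_W\overline{z_n}\to0$.

Finally, $i\partial_tw_n=Aw_n-w_n+\V w_n$, and the last two terms tend to $0$ in $L^2L^2$. Therefore
$$(a+K_a^*)z_n=A^{-1/2}aAw_n\to0\quad\textnormal{in }L^2L^2.$$
Since $K_a^*$ is compact, $az_n\to0$ in $L^2L^2$.
\end{proof}

\begin{crllr}\label{obsHF}
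There are $N$ and $C$ such that every solution $w\in Y_T$ of $Lw=\V w$ satisfies
$$\nor{w(0)}{H^1}\leq C\left(\nor{\Pi_Nw(0)}{H^1}+\nor{a\partial_tw}{L^2H^{-1}}\right).$$
\end{crllr}
\begin{proof}
Otherwise, there are solutions $w_n$ with $\nor{w_n(0)}{H^1}=1$, $\Pi_nw_n(0)\to0$ in $H^1$ and $a\partial_tw_n\to0$ in $L^2H^{-1}$. In particular, $w_n(0)\rightharpoonup0$. By Lemma \ref{shift}, Theorem \ref{compact} applies to $A^{1/2}w_n$. It gives $w_n(0)\to0$ in $H^1$, a contradiction.
\end{proof}

\section{Propagation of regularity and unique continuation}

\begin{thrm}\label{analytic}
Let $u\in Y_T$ solve \eqref{nls}, with $\partial_tu=0$ on $]0,T[\times\omega$.

In cases (A) and (B), for every $t_0\in\,]0,T[$, the map $h\mapsto u(t_0,\cdot+h)$ is analytic from $E$ to $H^1$.

In cases (C) and (D), the map $t\mapsto u(t)$ is analytic from $]0,T[$ to $H^2$.
\end{thrm}
\begin{proof}
Choose a real $a\in C^\infty(M)$ with $\supp a\subset\omega$ and $a=1$ on $\omega_0$. Fix $t_0$ and set $\phi_0=u(t_0)$. Take $\tau<T-t_0$ such that the flow $S$ of Proposition \ref{flow} is defined near $\phi_0$. Let $N$ be given by Corollary \ref{obsHF} for the solution $S(\phi_0)$ on $[0,\tau]$. Consider the map
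$$\Psi(\phi)=\left(\Pi_N\phi,\ a\partial_tS(\phi)\right)\in\Pi_NH^1\times L^2([0,\tau],H^{-1}).$$
It is analytic, because $\partial_tS(\phi)=i\Delta S(\phi)-if(S(\phi))$.

Corollary \ref{obsHF} says that $D\Psi(\phi_0)$ is bounded below. As it acts between Hilbert spaces, it has a bounded left inverse $\Lambda$. The differential of $\Lambda\circ\Psi$ at $\phi_0$ is the identity, so $\Lambda\circ\Psi$ has an analytic local inverse $G$. Since $\Psi(\phi_0)=(\Pi_N\phi_0,0)$, the map $\Phi(c)=G(\Lambda(c,0))$ is defined and analytic near $\Pi_N\phi_0$. For $\phi$ close to $\phi_0$ in $H^1$, we have obtained
\begin{equation}\label{recon}
a\partial_tS(\phi)=0\quad\Longrightarrow\quad\phi=\Phi(\Pi_N\phi).
\end{equation}

In cases (A) and (B), let $\phi_h=\phi_0(\cdot+h)$ for $h\in E$. Then $S(\phi_h)(t)=u(t_0+t,\cdot+h)$. For small $h$, we have $\supp a+h\subset\omega$, so \eqref{recon} gives $\phi_h=\Phi(\Pi_N\phi_h)$. Derivatives in the directions of $E$ are bounded operators on $\Pi_NH^1$. Hence $\Pi_N\phi_h=e^{h\cdot\nabla}\Pi_N\phi_0$ is analytic in $h$. So $h\mapsto\phi_h$ is analytic near $0$. Translations form a group of bounded operators, so it is analytic on all of $E$.

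In cases (C) and (D), we apply \eqref{recon} to $\phi=u(t)$ for $t$ close to $t_0$. The function $c(t)=\Pi_Nu(t)$ satisfies $u(t)=\Phi(c(t))$ and
$$c'=i\Delta c-i\Pi_Nf(\Phi(c)).$$
The map $f$ is a continuous polynomial map from $H^1$ to $L^2$. This is therefore an analytic differential equation in finite dimension. So $c$ is analytic, and $u$ is analytic with values in $H^1$. Then $\Delta u=f(u)-i\partial_tu$ is analytic with values in $L^2$.
\end{proof}

We recall the global Carleman estimate for the Laplacian, see \cite{FI,LLR}. For any nonempty open set $\omega$, there are a real function $\psi\in C^\infty(M)$ and $C>0$ such that
\begin{equation}\label{elliptic}
\lambda^{3/2}\nor{e^{\lambda\psi}v}{L^2}\leq C\nor{e^{\lambda\psi}\Delta v}{L^2}
\end{equation}
for all large $\lambda$ and all $v\in H^2$ vanishing on $\omega$. In case (D), $H^2$ includes the Dirichlet condition.

\begin{proof}[Proof of Theorem \ref{thmuc}]
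Fix $t_0\in\,]0,T[$. Since $\partial_tu\in C([0,T],H^{-1})$, the distribution $\partial_tu(t_0)$ vanishes on $\omega$.

Consider first cases (A) and (B), and let $\zeta\in C_0^\infty(\omega_0)$. By Theorem \ref{analytic} and the equation, $h\mapsto\langle\partial_tu(t_0,\cdot+h),\zeta\rangle$ is analytic on $E$. It vanishes near $0$, hence everywhere. So $\partial_tu(t_0)$ vanishes on all the sets $\omega_0+h$, $h\in E$. They cover $M$, because $\omega_0$ is invariant under $E^\perp$.

In cases (C) and (D), $z=\partial_tu$ is analytic with values in $H^2$ and solves $Lz=Vz+W\overline z$. The potentials are analytic with values in $L^\infty$. Let $z_j$, $V_j$, $W_j$ be the Taylor coefficients at $t_0$, and choose $\rho>0$ such that
$$\sum_j(2\rho)^j\left(\nor{z_j}{H^2}+\nor{V_j}{L^\infty}+\nor{W_j}{L^\infty}\right)<\infty.$$
Each $z_j$ vanishes on $\omega$, and
$$\Delta z_j=-i(j+1)z_{j+1}+\sum_{l\leq j}\left(V_{j-l}z_l+W_{j-l}\overline{z_l}\right).$$
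Set $Z_j=\rho^j\nor{e^{\lambda\psi}z_j}{L^2}$. Applying \eqref{elliptic} to $\rho^jz_j$ and summing, we get
$$\lambda^{3/2}\sum_{j<n}Z_j\leq Cn\sum_{j\leq n}Z_j,$$
with $C$ independent of $n\geq1$ and of large $\lambda$. Take $n=\lfloor\lambda^{5/4}\rfloor$. For large $\lambda$, we obtain $Z_0\leq Z_n$, that is,
$$\nor{z_0}{L^2}\leq C2^{-n}e^{\lambda(\max\psi-\min\psi)}.$$
Letting $\lambda\to\infty$ gives $\partial_tu(t_0)=z_0=0$.

Finally, suppose that $u=0$ on $]0,T[\times\omega$. By what precedes, $u$ is stationary and $\Delta u=f(u)\in L^2$. Thus $u\in H^2\subset L^\infty$ and $|\Delta u|\leq C|u|$. Estimate \eqref{elliptic} gives $u=0$.
\end{proof}

\section{Stabilization}

We keep the assumptions of Theorem \ref{thmstab}. The main point is the following observability estimate.

\begin{prpstn}\label{obsNL}
For all $T>0$ and $R_0>0$, there is $C>0$ such that the solutions of \eqref{damped} with $\nor{u_0}{H^1}\leq R_0$ satisfy
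$$\nor{u_0}{H^1}^2\leq C\int_0^T\nor{a\partial_tu}{H^{-1}}^2dt.$$
\end{prpstn}
\begin{proof}
Suppose that this fails. There are solutions $u_n$ with
$$\alpha_n=\nor{u_n(0)}{H^1}\in\,]0,R_0],\qquad\nor{a\partial_tu_n}{L^2H^{-1}}=o(\alpha_n).$$
By Theorem \ref{exist}, $\nor{u_n}{Y_T}\leq C\alpha_n$. Moreover, $Lu_n=f(u_n)+g_n$, where $g_n=aA^{-1}a\partial_tu_n$ is $o(\alpha_n)$ in $L^2H^1$.

\emph{First step: the weak limit is zero.} The sequence $\partial_tu_n$ is bounded in $L^2H^{-1}$. After extraction, $u_n\to u$ in $C([0,T],H^s)$ for every $s<1$. By Sobolev embedding, $f(u_n)\to f(u)$ in $L^\infty L^{6/5}$, hence in $L^\infty H^{-1}$. The limit $u$ lies in $L^\infty H^1\cap L^{4p}L^\infty$ and solves \eqref{nls}. Thus $f(u)\in L^2H^1$, and $u\in Y_T$ by \eqref{str1}. Also $a\partial_tu=0$, so $u$ is stationary by Theorem \ref{thmuc}. Pairing the equation with $u$ gives
$$\int_M|\nabla u|^2+P(|u|^2)|u|^2=0,$$
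so $u=0$.

Now $Lu_n$ is bounded in $L^2H^1$ and tends to $0$ in $L^2H^{-1}$. It therefore tends to $0$ in $L^2H^\sigma$. By \eqref{str2}, $u_n\to0$ in $L^{2p}L^\infty$.

\emph{Second step: linearization.} For $1\leq j\leq p$, we have
\begin{align*}
\nor{|u_n|^{2j}u_n}{L^1H^1}&\leq C\nor{u_n}{L^{2j}L^\infty}^{2j}\nor{u_n}{L^\infty H^1}=o(\alpha_n),\\
\nor{|u_n|^{2j}u_n}{L^\infty H^{-1}}&\leq C\nor{u_n}{L^\infty L^{3j}}^{2j}\nor{u_n}{L^\infty L^6}=o(\alpha_n).
\end{align*}
Put $c=P(0)>0$ and $w_n=\alpha_n^{-1}e^{it(\Delta-c)}u_n(0)$. Then $r_n=u_n/\alpha_n-w_n$ vanishes at $t=0$, and $Lr_n-cr_n$ tends to $0$ in $L^1H^1$ and in $L^2H^{-1}$. Hence $r_n\to0$ in $L^\infty H^1$ and $\partial_tr_n\to0$ in $L^2H^{-1}$. We obtain
$$Lw_n=cw_n,\qquad\nor{w_n(0)}{H^1}=1,\qquad a\partial_tw_n\to0\textnormal{ in }L^2H^{-1}.$$

Let $\phi$ be a weak limit point of $w_n(0)$. Theorem \ref{thmuc}, for the constant polynomial $c$, shows that $e^{it(\Delta-c)}\phi$ is stationary. Hence $\phi=0$. By Lemma \ref{shift}, $z_n=A^{1/2}w_n$ tends to $0$ in $L^2(]0,T[\times\omega_0)$. On the other hand, $Lz_n=cz_n$, $z_n(0)\rightharpoonup0$ and $\nor{z_n(0)}{L^2}=1$.

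In cases (A), (C) and (D), the projectors $\Pi_R$ have finite rank, and this contradicts Theorem \ref{compact}. In case (B), it contradicts the linear estimate
$$\nor{\phi}{L^2}\leq C\nor{e^{it\Delta}\phi}{L^2(]0,T[\times\omega_0)},$$
which holds on $\T^3$ for every nonempty open set and every $T>0$, see \cite{Ko,AM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstab}]
Fix $\mathcal E_0>0$. The set $\{\mathcal E\leq\mathcal E_0\}$ is bounded in $H^1$ and invariant under the damped flow. On this set, $\mathcal E$ is equivalent to the square of the $H^1$ norm. By \eqref{energy} and Proposition \ref{obsNL} with $T=1$, there is $q=q(\mathcal E_0)<1$ such that $\mathcal E(u(t+1))\leq q\,\mathcal E(u(t))$ for all $t\geq0$. This gives exponential decay. After a time depending only on $\mathcal E_0$, the energy is at most $1$. So the rate $\gamma$ can be chosen in terms of $q(1)$ alone.
\end{proof}

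\appendix
\section{Appendix}

On a closed manifold, the next lemma follows from pseudodifferential calculus. The proof below also covers the Dirichlet problem.

\begin{lmm}\label{commut}
For $b\in C^\infty(M)$, the operator $K_b=A^{1/2}bA^{-1/2}-b$ is compact on $L^2$.
\end{lmm}
\begin{proof}
From $A^{-1/2}=\frac1\pi\int_0^\infty s^{-1/2}(A+s)^{-1}ds$, we get
$$K_b=A^{1/2}[b,A^{-1/2}]=\frac1\pi\int_0^\infty s^{-1/2}A^{1/2}(A+s)^{-1}[A,b](A+s)^{-1}ds.$$
The commutator $[A,b]$ is a differential operator of order $1$. Hence $A^{1/2}(A+s)^{-1}$ and $[A,b](A+s)^{-1}$ are both compact on $L^2$, with norms $O((1+s)^{-1/2})$. The integral converges in operator norm.
\end{proof}

\end{document}
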